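\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Avg}{\mathsf{A}}

\title{Stronger Lower Bounds for Relaxed Locally Decodable Codes\\ via Parity Minorants and Rigid Patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for constant $q$, every $q$-query relaxed locally decodable code (RLDC) $C\colon\{0,1\}^k\to\{0,1\}^n$ has blocklength $n=\Omega((k/\log k)^{1+1/q})$.
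The code may be nonlinear, and its decoder may be adaptive with two-sided error.
The best previous exponent, due to Goldberg, Gur, and Saraogi, was $1+\frac{1}{(2+\varepsilon)q}$.
When $q$ is even and the error probability is below $1/(q+3)$, our bound reaches the best exponent known for ordinary locally decodable codes.
We also prove that $n=\Omega(k^{1+1/((2+\varepsilon)q)})$ for all $q$, with no loss depending on $q$ or on $\log k$.
Constant-rate RLDCs therefore need $\Omega(\log k)$ queries, improving on $\Omega(\log k/\log\log k)$.

The first proof bounds the decoder's acceptance probability from below by polynomials that can be read, two coordinates at a time, from copies of a quantum state.
The second uses a Kraft inequality to guess the heavy coordinates of an adaptive decoder at a cost of one bit each.
\end{abstract}

\section{Introduction}
A relaxed locally decodable code (RLDC) lets one read a single message bit from a noisy codeword with a few queries, provided that the decoder may give up when it notices corruption.

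Specifically, a code $C\colon\{0,1\}^k\to\{0,1\}^n$ is a $q$-RLDC if some randomized $q$-query algorithm behaves as follows on each index $i\in[k]$.
Given $C(x)$, it answers $x_i$ with probability at least $2/3$.
Given any word within the decoding radius of $C(x)$, it answers $1-x_i$ with probability at most $1/3$; it is free to answer $\bot$ instead of a bit.

The notion is due to Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan~\cite{BGHSV06}, whose construction has blocklength $k^{1+O(1/q)}$ (see~\cite{Gol24}).
A sequence of lower bounds~\cite{GL19,DGL23,Gol23,GGS26a} led to the recent theorem of Goldberg, Gur, and Saraogi~\cite{GGS26b}, who showed that every $q$-RLDC with constant decoding radius satisfies
\begin{equation}\label{eq:ggs}
 n=\Omega_\varepsilon\left(q^{-2}\left(\frac{k}{\log k}\right)^{1+\frac{1}{(2+\varepsilon)q}}\right).
\end{equation}

This bound leaves room in two places.
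The first is the exponent.
Even as the decoder's error tends to zero, the exponent in~\cite{GGS26b} only approaches $1+1/q$, whereas for ordinary locally decodable codes (LDCs) the exponent $1+2/(q-2)$ is known~\cite{KdW04,AGKM23,BHKL25,JM25}.
The second is the factor $q^2\log k$, which makes \eqref{eq:ggs} trivial for $q\ge\log k/\log\log k$.

We improve the bound in both places, with no additional assumption on the code or the decoder.
Our main result doubles the superlinear part of the exponent.

\begin{thm}\label{thm:intro-exponent}
Every $q$-RLDC $C\colon\{0,1\}^k\to\{0,1\}^n$ with constant decoding radius satisfies
\[
 n\ \ge\ 2^{-O(q)}\left(\frac{k}{\log k}\right)^{1+\frac1q}.
\]
\end{thm}

The factor $2^{-O(q)}$ is $k^{-o(1/q)}$ whenever $q=o(\sqrt{\log k})$.
For larger $q$ we have a second bound, which improves on \eqref{eq:ggs} by a factor of $\Omega(q^2\log k)$ for every $q$.

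\begin{thm}\label{thm:intro-lossless}
For every constant $\varepsilon>0$, every $q$-RLDC $C\colon\{0,1\}^k\to\{0,1\}^n$ with constant decoding radius satisfies
\[
 n=\Omega_\varepsilon\left(k^{1+\frac{1}{(2+\varepsilon)q}}\right),
\]
where the implied constant does not depend on $q$.
In particular, $n=O(k)$ implies $q=\Omega(\log k)$.
\end{thm}

Theorems~\ref{thm:exponent} and~\ref{thm:lossless} give both results for every decoding radius, every completeness probability $\alpha$, and every soundness probability $\beta$ with $\alpha+\beta>1$.
Put $\lambda=\alpha/(\alpha+\beta-1)$.
For constant $q$, the argument of~\cite{GGS26b} gives $k=O(n^{1-1/d}\log n)$ with $d=\lfloor\lambda q\rfloor+1$.
We obtain the same inequality with
\[
 d=\left\lfloor\frac{\lambda(q+1)}{2}\right\rfloor .
\]
For moderately small error, this is the exponent that Kerenidis and de Wolf~\cite{KdW04} proved for LDCs.

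\begin{cor}\label{cor:small-error}
Fix $q$, the decoding radius, and $\alpha,\beta$ with $\alpha>(q+2)(1-\beta)$.
Every RLDC with these parameters satisfies $k=O(n^{1-1/\lceil q/2\rceil}\log n)$.
\end{cor}

For even $q\ge4$, a better exponent in Corollary~\ref{cor:small-error} would also be new for LDCs.
We do not determine the optimal constant in the exponent $1+\Theta(1/q)$, nor the optimal query complexity at constant rate.

\subsection{Parity Minorants and Rigid Patches}
Each theorem rests on a short combinatorial statement about decision trees.

\paragraph{Parity minorants.}
The factor of two in~\cite{KdW04} comes from the fact that one quantum query reveals the parity of two bits.
A relaxed decoder may query its coordinates with widely different probabilities, and pairing coordinates of very different probability need not save anything.
We therefore modify the function being estimated.
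For each leaf of a decision tree we construct explicit polynomials, which we call \emph{parity minorants}, whose monomials can be paired efficiently.
Each lies below an average of the leaf's indicator over nearby words, which preserves soundness.
Their sum lies above a large multiple of the indicator, which preserves enough completeness (Lemma~\ref{lem:minorant}).

\paragraph{Rigid patches.}
A \emph{patch} overwrites some coordinates of a word.
There are $\binom nh2^h$ patches of size $h$, and a union bound over all of them causes the logarithmic loss in \eqref{eq:ggs}.
We show that for any list of decision trees, at most $2^h$ patches of size $h$ are \emph{rigid}: the trees query the patched coordinates many times, and share no other queries (Lemma~\ref{lem:kraft}).
We then design a decoder whose analysis involves only rigid patches.

\subsection{Related Work}
The closest work is~\cite{GGS26b}.
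We use its parameters $\alpha,\beta,\lambda$, its bitwise notion of sample-based decoding, and its strategy of estimating the decoder's output probabilities after guessing the heavy coordinates.
Such guessing goes back to Fischer, Lachish, and Vasudev~\cite{FLV15} for property testers and to Gur and Lachish~\cite{GL19} for RLDCs.
Treating all leaves of an adaptive decoder as one weighted family is due to~\cite{DGL23}, and averaging over degree thresholds appears in~\cite{Gol23,GGS26a}.
Lemma~\ref{lem:extraction} is a variant of the spreadness extraction lemma of~\cite{GGS26a}.
As reported in~\cite{GGS26b}, Carenini~\cite{Car26} proved a ranked extraction lemma for non-adaptive testers, and we do not claim the idea of ranking as new.

On the LDC side, the sampling argument is due to Katz and Trevisan~\cite{KT00}.
The quantum encoding that we use, the parity measurement, and the appeal to Nayak's bound~\cite{Nay99} are adapted from~\cite{KdW04}.

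LDC lower bounds were previously transferred to RLDCs by showing that the code is itself an LDC.
This is known for linear codes with soundness error below $2^{-\lfloor q/2\rfloor}$~\cite{GKMM25}, and for non-adaptive, perfectly complete decoders with soundness error below $2^{-q}$~\cite{CLM26}.
Both works resample heavy coordinates at random, as we do.
Corollary~\ref{cor:small-error} tolerates error of order $1/q$ and needs none of these structural assumptions, although for odd $q$ the reductions give a better exponent where they apply.
For $q=2$, Block et al.~\cite{BBC26} prove $n=2^{\Omega(k)}$ when $\alpha=1$ and $\beta>1/2$, and ask about imperfect completeness.
Corollary~\ref{cor:small-error} gives $n=2^{\Omega(k)}$ whenever $\alpha>4(1-\beta)$.

At constant rate, the best constructions use $(\log n)^{2+o(1)}$ queries~\cite{KM24,CY24}.

\subsection*{AI Disclosure}
This paper, including its proofs, was written by an AI model.
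It has not been checked by a human referee.

\section{Proof Overview}
This section is informal, and the later sections do not rely on it.
Fix a message index $i$, and let $f(y)$ be the probability that the relaxed decoder outputs $1$ on the word $y$.
If $x_i=1$ then $f(C(x))\ge\alpha$.
If $x_i=0$ then $f\le1-\beta=\alpha(1-1/\lambda)$ on an entire ball around $C(x)$.
We can thus lose any fraction of the acceptance probability smaller than $1/\lambda$ and still tell the two cases apart.

\subsection{From Sample-Based Decoders to Lower Bounds}
Suppose that each $x_i$ can be predicted from a random $p$-fraction of the coordinates of $c=C(x)$.
Then $k=O(pn)$ by an entropy argument.
The difficulty is that the decoder may depend on a few heavy coordinates, which the sample misses.
The known remedy is to try every assignment to them, estimate $f$ on each patched word, and take the maximum.
With $h$ guessed coordinates, a union bound over the assignments needs about $h$ independent runs of the decoder.

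\paragraph{Layers and queues.}
We find it useful to view the resulting tradeoff as a queue.
Sort the coordinates by how often they are queried, and cut them into layers $V_0,V_1,\dots,V_d$, from lightest to heaviest, whose sizes shrink by a factor $r\approx n^{1/d}$.
Take $p\approx1/r$.
Start with about $n$ runs of the decoder and pass through the layers in order.
In each layer, every run asks for one of its pending coordinates, and the $1/r$ fraction of runs whose request is in the sample survive.
On reaching layer $s$, enough runs remain to guess all the heavier layers.

The \emph{cut} $s$ is usable for a run if the run has no coordinate in $V_s$ and none still pending.
A queue that serves one coordinate per step is busy for at most $q$ steps.
Some cut therefore loses at most about a $q/d$ fraction of the runs, which leads to $d\approx\lambda q$.

\subsection{The Challenge of Pairing Queries}
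Replace the sample by about $n/r$ copies of a quantum state whose amplitudes are the bits of $c$.
A surviving run can now learn the parity of \emph{two} pending coordinates in each step.
We call this process the \emph{quantum sieve}.
One might hope that the queue is now busy for only $q/2$ steps, but this is false.
A run with one coordinate in each of $q$ layers still spoils $q$ cuts.
In general, half a step is wasted in every busy period that serves an odd number of coordinates.

\subsection{Our Approach}
We recover this half step by using soundness a second time.
At the cut $s\ge1$, we average $f$ over all assignments to $V_s$.
This is allowed because $V_s$ is smaller than the decoding radius.

\paragraph{Isolated queries.}
Let $I$ be the indicator function of an accepting leaf.
If a busy period serves a single coordinate, averaging over that bit retains half of $I$.
This is exactly the missing half step.

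\paragraph{Longer busy periods.}
Suppose that an odd busy period starts with the arrival of a set $B$ of at least three coordinates.
Averaging over $B$ gives a function $\bar I$ that retains only a $2^{-|B|}$ fraction of $I$.
However, at the \emph{last} cut of the period, the queue is just one coordinate behind.
At that cut we can read every monomial of $I$ that omits an element of $B$.
If $\chi$ is the suitably signed parity of $B$, this includes all monomials of
\[
 g=\tfrac12\bigl(I-(1+\chi)\bar I\bigr).
\]
Now $g\le I$ and $g+\bar I\ge I/2$ everywhere, so the first and last cuts together supply the half step.
These inequalities hold pointwise, so they can be summed over all leaves of an adaptive decoder.
Only the period that starts at $V_0$ is not repaired, because $V_0$ is too large to corrupt.
The total loss is $(q+1)/2$ out of $d+1$ cuts.

\subsection{Removing the Logarithmic Factors}
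For $q\approx\log k$ we return to classical samples, and we can afford to lose only constant factors.
Our decoder draws a long list of decision trees.
It outputs $1$ if it finds a patch of size at most $t$ and $\Theta(Kt)$ trees that accept the patched word, such that their remaining queries are sampled and pairwise disjoint.
Here $K$ is a large constant.
A restriction on the positions of these trees in the list compensates for their chance of being sampled.

For soundness, we discard a few trees and apply Hall's theorem to find at most $3t$ trees for which the patch is rigid.
These trees leave at most $2^t$ possibilities for a patch of any given size.
The other trees are independent of them, and so serve as a fresh test of the patch.
A first moment calculation then bounds the error by $K^{O(t)}e^{-\Omega(Kt)}$, which involves neither $n$ nor $q$.

\section{Preliminaries}

\subsection{Basic notation and facts}
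We write $a_+=\max(a,0)$ and $\N=\{1,2,\dots\}$.
The symbols $\log$ and $\ln$ denote the binary and natural logarithms, and $h_2$ is the binary entropy function.

\paragraph{Words and polynomials.}
From now on, codeword symbols are written as $\pm1$.
For $y\in\pmo^n$ and $A\subseteq[n]$, let $y_A=\prod_{j\in A}y_j$, and let $y|_A$ be the restriction of $y$ to $A$.
For $\kappa\in\pmo^H$, the word $y_{H\leftarrow\kappa}$ equals $\kappa$ on $H$ and $y$ elsewhere.
Every $g\colon\pmo^n\to\mathbb R$ has a unique expansion $g(y)=\sum_A\widehat g(A)y_A$.
The \emph{monomials} of $g$ are the sets $A$ with $\widehat g(A)\ne0$, and $\|\widehat g\|_1=\sum_A|\widehat g(A)|$.
For $z\in\pmo^S$, the indicator of the event $y|_S=z$ is
\[
 I_{S,z}(y)=2^{-|S|}\sum_{A\subseteq S}z_Ay_A .
\]

\begin{fact}[Hoeffding's inequality]\label{fact:hoeffding}
The average of $N$ independent random variables with values in $[-M,M]$ deviates from its mean by $\gamma$ or more with probability at most $2\exp(-N\gamma^2/(2M^2))$.
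\end{fact}

\subsection{Classical and Quantum Information}
A measurement is a finite family of positive semidefinite matrices $M_a$ whose sum is the identity.
Applied to a unit vector $\psi$, it returns $a$ with probability $\langle\psi,M_a\psi\rangle$.
A randomized procedure that measures several copies of $\psi$ one at a time, choosing each measurement from the earlier outcomes, is a single measurement on the tensor product of the copies.
The only result we need from quantum information theory is the following.

\begin{fact}[Nayak~\cite{Nay99}]\label{fact:nayak}
Let $x\mapsto\rho_x$ map $\{0,1\}^k$ to states on $m$ qubits.
Suppose that for each $i\in[k]$ there is a measurement which, for every $x$, returns $x_i$ with probability at least $2/3$ when applied to $\rho_x$.
Then $m\ge(1-h_2(1/3))k$.
\end{fact}

Its classical counterpart is stated in~\cite{GGS26b} for deterministic decoders.
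We allow internal randomness, which does not change the proof.

\begin{fact}\label{fact:sample}
Let $C\colon\{0,1\}^k\to\pmo^n$, and let $W\subseteq[n]$ contain each coordinate independently with probability $p$.
Suppose that for each $i$ some randomized algorithm, given $(W,C(x)|_W)$, outputs $x_i$ with probability at least $2/3$ for every $x$.
Then $pn\ge(1-h_2(1/3))k$.
\end{fact}
\begin{proof}
Let $X$ be a uniform message and $Y=(W,C(X)|_W)$.
Fano's inequality bounds the entropy of each $X_i$ given $Y$ by $h_2(1/3)$.
So the mutual information between $X$ and $Y$ is at least $(1-h_2(1/3))k$.
Since $W$ is independent of $X$, this information is at most the entropy of $C(X)|_W$ given $W$, which is at most $\E|W|=pn$.
\end{proof}

\subsection{Relaxed Locally Decodable Codes}
\begin{definition}
A map $C\colon\{0,1\}^k\to\pmo^n$ is a \emph{$(q,\delta,\alpha,\beta)$-RLDC} if there is a randomized algorithm $\mathcal B$ that receives $i\in[k]$, makes at most $q$ possibly adaptive queries to $y\in\pmo^n$, outputs an element of $\{0,1,\bot\}$, and satisfies the following for all $x$ and $i$.
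\begin{enumerate}
 \item (Completeness) $\Pr[\mathcal B^{C(x)}(i)=x_i]\ge\alpha$.
 \item (Soundness) If $y$ and $C(x)$ differ in at most $\delta n$ coordinates, then $\Pr[\mathcal B^y(i)\in\{x_i,\bot\}]\ge\beta$.
\end{enumerate}
\end{definition}

A $q$-RLDC has $\alpha=\beta=2/3$.
We always assume that $q\ge1$, $k\ge2$, $0<\delta\le1$, and $\alpha+\beta>1$.
Without the last assumption there are RLDCs with $n=k$~\cite{GGS26b}.
Throughout, we write
\[
 \lambda=\frac{\alpha}{\alpha+\beta-1}\ge1,\qquad\qquad \sigma=1-\beta=\alpha\left(1-\frac1\lambda\right).
\]

For a fixed $i$, the decoder is a distribution $\tau$ over decision trees of depth at most $q$ that do not repeat a query along a path.
A tree $T$ \emph{accepts} $y$ if it outputs $1$ on $y$, and $Q_T(y)$ is the set of coordinates it queries on $y$.
The function $f(y)=\Pr_{T\sim\tau}[T\text{ accepts }y]$ satisfies
\begin{align}
 x_i=1&\implies f(C(x))\ge\alpha,\label{eq:yes}\\
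 x_i=0&\implies f(y)\le\sigma\ \text{ for all $y$ within Hamming distance $\delta n$ of $C(x)$.}\label{eq:no}
\end{align}
We use nothing else about the decoder.
As $\alpha>\sigma$, these two properties force $C$ to be injective, so $k\le n$.

\section{Parity Minorants and the Quantum Sieve}\label{sec:tools}
This section develops the tools for Theorem~\ref{thm:intro-exponent}.
Section~\ref{sec:readable} defines readable monomials, Section~\ref{sec:minorants} builds minorants from them, and Section~\ref{sec:sieve} evaluates them on a quantum state.

\subsection{Layers and Readable Sets}\label{sec:readable}
Fix integers $d\ge1$ and $r\ge2$ with $r^d\le n$.
Let $n_s=r^{d-s}$ for $0\le s\le d$, and define the \emph{layers}
\[
 V_0=[n]\setminus[n_0],\qquad V_s=[n_{s-1}]\setminus[n_s]\quad(1\le s\le d).
\]
Thus $V_0\cup\dots\cup V_s=[n]\setminus[n_s]$.
For $s\ge1$, let $\Avg_s$ be the operator that averages over $V_s$:
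\[
 (\Avg_sg)(y)=\E_{\kappa\in\pmo^{V_s}}\bigl[g(y_{V_s\leftarrow\kappa})\bigr].
\]
Let $\Avg_0$ be the identity operator.

\begin{definition}[Backlog and readable sets]
The \emph{backlogs} of a set $A\subseteq[n]$ are given by
\[
 b_0(A)=0,\qquad b_{s+1}(A)=\bigl(b_s(A)+|A\cap V_s|-2\bigr)_+ .
\]
The set $A$ is \emph{$s$-readable} if $b_s(A)=0$ and $A\cap V_s=\emptyset$.
\end{definition}

Backlogs are monotone in $A$, so subsets of $s$-readable sets are $s$-readable.

\begin{claim}[Schedules]\label{claim:schedule}
If $A$ is $s$-readable, then $A\setminus[n_s]$ can be partitioned into possibly empty sets $P_0(A),\dots,P_{s-1}(A)$ with $|P_t(A)|\le2$ and $P_t(A)\cap[n_t]=\emptyset$.
\end{claim}
\begin{proof}
For $t=0,\dots,s-1$, let $P_t(A)$ consist of two elements of $A\cap(V_0\cup\dots\cup V_t)$ that are not yet used, or all of them if fewer than two remain.
By induction, exactly $b_{t+1}(A)$ elements of this set are unused after step $t$.
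Since $b_s(A)=0$ and $A\cap V_s=\emptyset$, all of $A\setminus[n_s]$ gets used.
\end{proof}

\subsection{Parity Minorants}\label{sec:minorants}
\begin{lemma}[Parity minorants]\label{lem:minorant}
Let $S\subseteq[n]$, $z\in\pmo^S$, and $I=I_{S,z}$.
There are functions $g_0,\dots,g_d\colon\pmo^n\to\mathbb R$ such that:
\begin{enumerate}
 \item Every monomial of $g_s$ is an $s$-readable subset of $S$, and $\|\widehat{g_s}\|_1\le1$.
 \item $g_s\le\Avg_sI$ pointwise.
 \item $\sum_{s=0}^dg_s\ge\bigl(d+1-\frac{|S|+1}{2}\bigr)I$ pointwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_s=|S\cap V_s|$ and $b_s=b_s(S)$.
Partition $\{0,\dots,d\}$ into intervals, called \emph{periods}, by starting a new period at each $s$ with $b_s=0$.
Consider a period $\{t,\dots,t'\}$.
Let $m=t'-t+1$ be its length and let $a=a_t+\dots+a_{t'}$.
We will define $g_t,\dots,g_{t'}$ so that Items 1 and 2 hold and
\begin{equation}\label{eq:period}
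 \sum_{s=t}^{t'}g_s\ \ge\ \left(m-\frac a2-\frac{\mathbf 1[t=0]}{2}\right)I .
\end{equation}
Since $I\ge0$ and $\sum_sa_s\le|S|$, summing \eqref{eq:period} over the periods gives Item 3.

The backlogs $b_{t+1},\dots,b_{t'}$ are positive, so $b_{s+1}=b_s+a_s-2$ for $t\le s<t'$.
Hence
\begin{equation}\label{eq:last}
 b_{t'}+a_{t'}=a-2(m-1).
\end{equation}
If $m\ge2$ then $b_{t'}\ge1$, and so $a\ge2m-1$.
The following four cases are therefore exhaustive.

\paragraph{Case 1: $m=1$ and $a=0$.}
Here $S$ is $t$-readable and $\Avg_tI=I$.
Take $g_t=I$.

\paragraph{Case 2: $a\ge2m$, or $a=2m-1$ and $t=0$.}
The right side of \eqref{eq:period} is nonpositive.
Take $g_s=0$ throughout the period.

\paragraph{Case 3: $m=1$, $a=1$, and $t\ge1$.}
Take $g_t=\Avg_tI$.
Its expansion consists of the terms of $I$ indexed by subsets of $S\setminus V_t$, and $S\setminus V_t$ is $t$-readable because $b_t=0$.
This gives Item 1, and Item 2 holds with equality.
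Only one coordinate of $S$ is averaged, so $g_t\ge I/2$, which is \eqref{eq:period}.

\paragraph{Case 4: $m\ge2$, $a=2m-1$, and $t\ge1$.}
By \eqref{eq:last}, $b_{t'}=1$ and $a_{t'}=0$.
Let $B=S\cap V_t$, which is nonempty since $b_{t+1}>0$, and let $\chi(y)=z_By_B$.
Define
\[
 g_t=\Avg_tI,\qquad g_{t'}=\tfrac12\bigl(I-(1+\chi)\Avg_tI\bigr),\qquad g_s=0\quad(t<s<t').
\]
Items 1 and 2 hold for $g_t$ as in Case 3.
Since $\chi\in\pmo$ and $\Avg_tI\ge0$, we have
\[
 g_{t'}\le\frac I2\le I=\Avg_{t'}I
 \qquad\text{and}\qquad
 g_t+g_{t'}=\frac I2+\frac{1-\chi}{2}\,\Avg_tI\ge\frac I2 .
\]
These are Item 2 for $g_{t'}$ and inequality \eqref{eq:period}.

It remains to check Item 1 for $g_{t'}$.
In the expansion of $I$, the terms with $A\cap B=\emptyset$ sum to $\Avg_tI$, and the terms with $A\supseteq B$ sum to $\chi\Avg_tI$.
Thus
\[
 g_{t'}(y)=2^{-|S|-1}\sum_{\substack{A\subseteq S\\ \emptyset\ne A\cap B\ne B}}z_Ay_A .
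\]
The norm bound follows, and every monomial is contained in $S'=S\setminus\{j\}$ for some $j\in B$.
The set $S'$ has one element fewer than $S$ in $V_t$, and agrees with $S$ on all other layers.
Because $b_{t+1},\dots,b_{t'}\ge1$, induction on $s$ gives $b_s(S')=b_s-1$ for $t<s\le t'$.
In particular $b_{t'}(S')=0$.
As $a_{t'}=0$, the set $S'$ is $t'$-readable, and so are its subsets.
\end{proof}

\subsection{The Quantum Sieve}\label{sec:sieve}
Let $\ket0,\dots,\ket n$ be an orthonormal basis.
To a word $c\in\pmo^n$ we associate the unit vector
\[
 \psi_c=\frac1{\sqrt2}\ket0+\frac1{\sqrt{2n}}\sum_{j=1}^nc_j\ket j ,
\]
which fits in $\lceil\log(n+1)\rceil$ qubits.
We need a version of the parity measurement of~\cite{KdW04} that answers every request in a list with exactly the same probability.

\begin{claim}[Parity measurement]\label{claim:measure}
Let $\Delta\ge1$, and let $(P_h)_{h\in U}$ be subsets of $[n]$ of size at most two.
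Suppose that $|U|\le\Delta n$ and that every coordinate lies in $P_h$ for at most $\Delta$ indices $h$.
There is a measurement which, for every $c$, acts on $\psi_c$ as follows.
For each $h\in U$ it returns $(h,c_{P_h})$ with probability exactly $1/(2\Delta n)$, and with the remaining probability it reports failure.
\end{claim}
\begin{proof}
Put $c_0=1$, $e_0=\ket0/\sqrt n$, and $e_j=\ket j$ for $j\in[n]$.
Then $\langle e_j,\psi_c\rangle=c_j/\sqrt{2n}$ for $0\le j\le n$.
Pad each $P_h$ with zeros to a pair $(u,v)$, so that $c_{P_h}=c_uc_v$.
For $\zeta\in\pmo$ define
\[
 M_{h,\zeta}=\frac1{4\Delta}(e_u+\zeta e_v)(e_u+\zeta e_v)^{\top}.
\]
We have $M_{h,1}+M_{h,-1}=\frac1{2\Delta}(e_ue_u^\top+e_ve_v^\top)$.
So $\sum_{h,\zeta}M_{h,\zeta}$ is diagonal.
Its entry at $j\in[n]$ is at most $1/2$, and its entry at $0$ is at most $|U|/(\Delta n)\le1$.
Adding a failure outcome therefore completes these matrices to a measurement.
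Finally,
\[
 \langle\psi_c,M_{h,\zeta}\psi_c\rangle=\frac{(c_u+\zeta c_v)^2}{8\Delta n},
\]
which is $1/(2\Delta n)$ if $\zeta=c_uc_v$ and zero otherwise.
\end{proof}

\begin{lemma}[Quantum sieve]\label{lem:sieve}
Let $0\le s\le d$, and let $1\le K\le\Delta$ be integers.
Let $\mathcal D$ be a distribution over pairs $(A,\xi)$, where $A$ is $s$-readable and $\xi\in\{-1,0,1\}$, such that $\Pr[j\in A]\le q/j$ for all $j\in[n]$.
There is a procedure which, given copies of $\psi_c$ for an unknown $c$, outputs $Kn_s$ triples $(A_h,\xi_h,\zeta_h)$ such that:
\begin{enumerate}
 \item The pairs $(A_h,\xi_h)$ are independent samples from $\mathcal D$.
 \item The expected fraction of triples with $\zeta_h\ne c_{A_h\setminus[n_s]}$ is at most $2qKd/\Delta$.
 \item The expected number of copies used is at most $4d\Delta n/r$.
\end{enumerate}
For $s=0$, it uses no copies and all the signs $\zeta_h$ are correct.
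\end{lemma}
\begin{proof}
Fix a schedule for each $s$-readable set as in Claim~\ref{claim:schedule}, and let $N_t=Kn_t$.
Let $U_0=[N_0]$.
For each $h\in U_0$, draw $(A_h,\xi_h)\sim\mathcal D$ independently and set $\zeta_h=1$.
Round $t=0,\dots,s-1$ starts from a set $U_t$ of size $N_t$ and proceeds as follows.
\begin{itemize}
 \item Call $h\in U_t$ \emph{congested} if some $j\in P_t(A_h)$ lies in $P_t(A_{h'})$ for at least $\Delta$ other indices $h'\in U_t$.
 The request of $h$ is $\emptyset$ if $h$ is congested, and $P_t(A_h)$ otherwise.
 \item Apply the measurement of Claim~\ref{claim:measure} for these requests to fresh copies of $\psi_c$, until $N_{t+1}$ distinct indices have been returned.
 \item Let $U_{t+1}$ be the set of these indices.
 For each $h\in U_{t+1}$, multiply $\zeta_h$ once by the parity returned with $h$.
\end{itemize}
The claim applies because each coordinate lies in at most $\Delta$ requests and $N_t\le Kn\le\Delta n$.
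The output consists of the triples indexed by $U_s$.

\paragraph{Independence.}
The measurement returns all indices with equal probability.
So, conditioned on all the pairs $(A_h,\xi_h)$ and on $U_0,\dots,U_t$, the set $U_{t+1}$ is a uniformly random subset of $U_t$ of size $N_{t+1}$.
The chain $U_0\supseteq\dots\supseteq U_s$ is therefore independent of the pairs, which proves Item 1.

\paragraph{Correctness.}
If $h\in U_s$ was never congested, then $\zeta_h=\prod_{t<s}c_{P_t(A_h)}=c_{A_h\setminus[n_s]}$.
Condition on the chain, fix $h\in U_s$ and a round $t$, and condition also on $A_h$.
The other pairs are still independent samples from $\mathcal D$.
Each $j\in P_t(A_h)$ exceeds $n_t$, so the expected number of other $h'\in U_t$ with $j\in A_{h'}$ is at most $N_tq/n_t=qK$.
By Markov's inequality, $h$ is congested in round $t$ with probability at most $2qK/\Delta$.
Summing over the at most $d$ rounds proves Item 2.

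\paragraph{Number of copies.}
During round $t$, each measurement returns a new index with probability at least $(N_t-N_{t+1})/(2\Delta n)\ge N_t/(4\Delta n)$, since $r\ge2$.
The expected length of the round is thus at most $4\Delta nN_{t+1}/N_t=4\Delta n/r$, which proves Item 3.
\end{proof}

\section{Proof of the First Lower Bound}
We now prove the general form of Theorem~\ref{thm:intro-exponent}.

\begin{theorem}\label{thm:exponent}
Let $C\colon\{0,1\}^k\to\pmo^n$ be a $(q,\delta,\alpha,\beta)$-RLDC with $\alpha+\beta>1$.
Let $d\ge\lfloor\lambda(q+1)/2\rfloor$ be an integer, and put
\[
 \eta=\alpha\left(\frac1\lambda-\frac{q+1}{2(d+1)}\right).
\]
Then, with an absolute implied constant,
\[
 k=O\left(\frac{q\,8^q\,d^4}{\eta^3}\cdot\frac{n\log n}{(\delta n)^{1/d}}\right).
\]
\end{theorem}

Note that $d\ge1$, and that $0<\eta\le1$ because $d+1>\lambda(q+1)/2$.
Let $r=\lfloor(\delta n)^{1/d}\rfloor$.
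If $r<2$, the theorem follows from $k\le n$.
We therefore assume $r\ge2$ and use the notation of Section~\ref{sec:tools}, with $n_0=r^d\le\delta n$.

\subsection{Quantum Decoders from RLDCs}
Set
\[
 K=\left\lceil\frac{160\cdot4^q}{\eta^2}\right\rceil,\qquad
 \Delta=\left\lceil\frac{144\cdot2^q\,qKd^2}{\eta}\right\rceil,\qquad
 L=\left\lceil\frac{36d^2\Delta n}{r}\right\rceil .
\]

\begin{lemma}\label{lem:quantum-decoder}
For each $i\in[k]$ there is a measurement on $L$ copies of $\psi_{C(x)}$ which, for every $x$, returns $x_i$ with probability at least $2/3$.
\end{lemma}

For the rest of this subsection, fix $i$ and write $c=C(x)$.

\subsubsection{Constructing the Decoder}
Let $w_{S,z}$ be the probability that $T\sim\tau$ has an accepting leaf whose path queries exactly $S$ and receives the answers $z$.
Each word reaches one leaf, and each tree has at most $2^q$ leaves, so
\[
 f=\sum_{S,z}w_{S,z}I_{S,z},\qquad\sum_{S,z}w_{S,z}\le2^q,
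\]
where the sums range over $|S|\le q$.
The weights $w(j)=\sum_{S\ni j}\sum_zw_{S,z}$ add up to at most $q2^q$.
Rename the coordinates so that $w(1)\ge w(2)\ge\cdots$, which gives $w(j)\le q2^q/j$.
The renaming depends on $i$, but the decoder implements it by permuting basis vectors, so the state it receives does not depend on $i$.

Let $g^{S,z}_0,\dots,g^{S,z}_d$ be the parity minorants of $I_{S,z}$, and define
\[
 G_s=\sum_{S,z}w_{S,z}\,g_s^{S,z},\qquad\qquad
 \Phi(c)=\max_{0\le s\le d}\ \max_{\kappa\in\pmo^{[n_s]}}G_s\bigl(c_{[n_s]\leftarrow\kappa}\bigr).
\]
By Item 1 of Lemma~\ref{lem:minorant}, all monomials of $G_s$ are $s$-readable, $\|\widehat{G_s}\|_1\le2^q$, and $\sum_{A\ni j}|\widehat{G_s}(A)|\le w(j)$.
Let $\mathcal D_s$ output $(A,\operatorname{sign}\widehat{G_s}(A))$ with probability $2^{-q}|\widehat{G_s}(A)|$, and $(\emptyset,0)$ with the remaining probability.
Then $\mathcal D_s$ meets the hypothesis of Lemma~\ref{lem:sieve}, and
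\begin{equation}\label{eq:unbiased}
 G_s(y)=2^q\E_{(A,\xi)\sim\mathcal D_s}[\xi\,y_A].
\end{equation}

\begin{construction}\label{con:quantum}
For each $s=0,\dots,d$, run the quantum sieve on $\mathcal D_s$.
Using its output, compute for every $\kappa\in\pmo^{[n_s]}$ the estimate
\[
 \widetilde G_s(\kappa)=\frac{2^q}{Kn_s}\sum_h\xi_h\,\zeta_h\,\kappa_{A_h\cap[n_s]} .
\]
Let $\widetilde\Phi=\max_{s,\kappa}\widetilde G_s(\kappa)$.
Output $1$ if $\widetilde\Phi\ge\sigma+\eta/2$, and output $0$ otherwise.
\end{construction}

The sieve produces classical data, so trying all assignments $\kappa$ needs no further copies of the state.

\subsubsection{Analysis of the Decoder}
We first analyze the construction with an unlimited supply of copies.

\begin{claim}[Separation]\label{claim:separation}
If $x_i=0$ then $\Phi(c)\le\sigma$, and if $x_i=1$ then $\Phi(c)\ge\sigma+\eta$.
\end{claim}

\begin{claim}[Estimation]\label{claim:estimation}
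With probability at least $7/9$, we have $|\widetilde\Phi-\Phi(c)|<\eta/2$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:quantum-decoder} from the two claims]
By the claims, Construction~\ref{con:quantum} outputs $x_i$ with probability at least $7/9$.
By Lemma~\ref{lem:sieve}, it uses at most $4d^2\Delta n/r\le L/9$ copies in expectation.
Stop it and output $0$ if it asks for more than $L$ copies.
By Markov's inequality, this adds at most $1/9$ to the error.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:separation}]
Let $x_i=0$ and $y=c_{[n_s]\leftarrow\kappa}$.
Item 2 of Lemma~\ref{lem:minorant} gives $G_s(y)\le(\Avg_sf)(y)$.
The right side is an average of $f$ over words that agree with $c$ outside $[n_0]$, because $V_s\subseteq[n_0]$ for $s\ge1$ and $\Avg_0$ is the identity.
As $n_0\le\delta n$, it is at most $\sigma$ by \eqref{eq:no}.

Let $x_i=1$.
Choosing $\kappa=c|_{[n_s]}$, and then using Item 3 of Lemma~\ref{lem:minorant} and \eqref{eq:yes}, we get
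\[
 \Phi(c)\ge\frac1{d+1}\sum_{s=0}^dG_s(c)\ge\left(1-\frac{q+1}{2(d+1)}\right)f(c)\ge\left(1-\frac{q+1}{2(d+1)}\right)\alpha=\sigma+\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:estimation}]
Define $G^*_s(\kappa)$ like $\widetilde G_s(\kappa)$, with the true parity $c_{A_h\setminus[n_s]}$ in place of $\zeta_h$.
By \eqref{eq:unbiased} and Item 1 of Lemma~\ref{lem:sieve}, it is an average of $Kn_s$ independent variables in $[-2^q,2^q]$ with mean $G_s(c_{[n_s]\leftarrow\kappa})$.
By Fact~\ref{fact:hoeffding}, it deviates from this mean by $\eta/4$ or more with probability at most
\[
 2\exp\left(-\frac{Kn_s\eta^2}{32\cdot4^q}\right)\le2e^{-5n_s}.
\]
The $n_s$ are distinct positive integers.
So the probability of such a deviation for some $s$ and $\kappa$ is at most $2\sum_{m\ge1}(2e^{-5})^m<1/9$.

Let $\phi_s$ be the fraction of incorrect signs in the sieve for $\mathcal D_s$, and let $\phi=\sum_s\phi_s$.
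For all $s$ and $\kappa$ we have $|\widetilde G_s(\kappa)-G_s^*(\kappa)|\le2^{q+1}\phi$.
Since $\phi_0=0$, Item 2 of Lemma~\ref{lem:sieve} gives $\E\phi\le2qKd^2/\Delta$.
Hence
\[
 \Pr\bigl[2^{q+1}\phi\ge\eta/4\bigr]\le\frac{16\cdot2^q\,qKd^2}{\eta\Delta}\le\frac19 .
\]
Outside these two events, every estimate has error less than $\eta/2$, and so does their maximum.
\end{proof}

\subsection{Completing the Proof}
\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Lemma~\ref{lem:quantum-decoder} and Fact~\ref{fact:nayak} give $k=O(L\log n)$.
The theorem follows from $L=O(q8^qd^4\eta^{-3}\,n/r)$ and $r\ge(\delta n)^{1/d}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-exponent}]
For $\alpha=\beta=2/3$ we have $\lambda=2$.
Take $d=q+1$, so that $\eta=1/(3(q+2))$.
For constant $\delta$, Theorem~\ref{thm:exponent} yields
\[
 k\le2^{O(q)}\,n^{q/(q+1)}\log n .
\]
If $n>k^2$ there is nothing to prove.
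Otherwise $\log n\le2\log k$, and we raise both sides to the power $1+1/q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small-error}]
The hypothesis gives $1/\lambda=1-(1-\beta)/\alpha>(q+1)/(q+2)$.
Therefore $(q+1)/2\le\lambda(q+1)/2<(q+2)/2$, and $\lfloor\lambda(q+1)/2\rfloor=\lceil q/2\rceil$.
Apply Theorem~\ref{thm:exponent} with this $d$.
\end{proof}

\section{Rigid Patches}
This section develops the tools for Theorem~\ref{thm:intro-lossless}.
Section~\ref{sec:kraft} is used for soundness, and Section~\ref{sec:extraction} for completeness.
No quantum argument appears in the rest of the paper.

\subsection{A Kraft Inequality}\label{sec:kraft}
Fix a word $c\in\pmo^n$.
A \emph{patch} is a pair $\pi=(H,\kappa)$ with $H\subseteq[n]$ and $\kappa\in\pmo^H$.
We write $|\pi|=|H|$ and $c^\pi=c_{H\leftarrow\kappa}$.
The \emph{petal} of a decision tree $T$ under $\pi$ is
\[
 L_\pi(T)=Q_T(c^\pi)\setminus H .
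\]
In a list of trees, repetitions are allowed and count as different members.

\begin{definition}[Rigid patch]
A patch $\pi=(H,\kappa)$ is \emph{rigid} for a finite list of trees $(T_u)_{u\in J}$ if:
\begin{enumerate}
 \item The petals $L_\pi(T_u)$, $u\in J$, are pairwise disjoint.
 \item For every $A\subseteq H$, at least $3|A|$ indices $u\in J$ satisfy $Q_{T_u}(c^\pi)\cap A\ne\emptyset$.
\end{enumerate}
\end{definition}

\begin{lemma}[Kraft inequality for rigid patches]\label{lem:kraft}
For every finite list of trees, $\sum_{\pi\ \mathrm{rigid}}2^{-|\pi|}\le1$.
In particular, at most $2^h$ patches of size $h$ are rigid for the list.
\end{lemma}
\begin{proof}
We show that distinct rigid patches $\pi=(H,\kappa)$ and $\pi'=(H',\kappa')$ disagree at some coordinate of $H\cap H'$.
The subcubes $\{y:y|_H=\kappa\}$ are then pairwise disjoint, so their densities $2^{-|H|}$ sum to at most $1$.

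Suppose that $\kappa$ and $\kappa'$ agree on $H\cap H'$.
Then $H\ne H'$, and the words $c^\pi$ and $c^{\pi'}$ agree outside $H\triangle H'$.
By symmetry, assume that $A=H\setminus H'$ is at least as large as $H'\setminus H$.
Then $A\ne\emptyset$ and $|H\triangle H'|\le2|A|$.

At least $3|A|$ trees in the list query a coordinate of $A$ on input $c^\pi$.
Map each of them to the first coordinate of $H\triangle H'$ that it queries on $c^\pi$.
Its earlier queries have the same answers in both words, so it queries this coordinate on $c^{\pi'}$ as well.
If the coordinate is in $H\setminus H'$, it belongs to the tree's petal under $\pi'$.
If it is in $H'\setminus H$, it belongs to the tree's petal under $\pi$.
Petals are disjoint under each of the two patches, so the map is injective.
This gives $3|A|\le2|A|$, a contradiction.
\end{proof}

Any patch with disjoint petals can be made rigid at a small cost.

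\begin{lemma}[Pruning]\label{lem:pruning}
Let $(T_u)_{u\in U}$ be a finite list of trees whose petals under $\pi$ are pairwise disjoint.
There are a patch $\pi'$ with $|\pi'|\le|\pi|$ and sets $J\subseteq U'\subseteq U$ such that:
\begin{enumerate}
 \item For $u\in U'$, the tree $T_u$ has the same output and the same petal under $\pi'$ as under $\pi$.
 \item $|J|=3|\pi'|$, and $\pi'$ is rigid for $(T_u)_{u\in J}$.
 \item $|U'\setminus J|\ge|U|-3|\pi|$.
\end{enumerate}
\end{lemma}
\begin{proof}
As long as some nonempty set $A$ of patched coordinates meets the query sets of fewer than $3|A|$ of the remaining trees, remove those trees and remove $A$ from the patch.
The other trees do not query $A$, so their executions and petals do not change.
Let $\pi'=(H',\kappa')$ and $U'$ be the final patch and index set.
At most $3(|\pi|-|\pi'|)$ trees were removed.

Every $A\subseteq H'$ now meets at least $3|A|$ of the remaining query sets.
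Apply Hall's theorem to three copies of each element of $H'$.
It assigns to each $j\in H'$ three indices in $U'$ whose trees query $j$, with no index assigned twice.
The set $J$ of assigned indices satisfies Items 2 and 3.
\end{proof}

\subsection{Extracting Ranked Spreadness}\label{sec:extraction}
We need a form of spreadness extraction in which the size of the heavy set and the bound on the remaining degrees contain no factor of $q$.

\begin{lemma}\label{lem:extraction}
Let $\nu$ be a distribution over subsets of $[n]$ of size at most $q$, and let $\deg(j)=\Pr_{S\sim\nu}[j\in S]$.
Let $R,r>1$ be real numbers with $\gamma:=q\ln(er)/\ln R<1$.
There are an integer $1\le t\le R$, a set $H\subseteq[n]$ with $|H|\le t$, and a family $\G$ with $\nu(\G)\ge1-\gamma$, such that the following holds.
If $S\in\G$, and $j_1,j_2,\dots$ lists $S\setminus H$ in order of non-increasing degree, then
\[
 \deg(j_\ell)\le\frac1{t\,r^\ell}\qquad\text{for every }\ell .
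\]
\end{lemma}
\begin{proof}
For $\theta\ge0$, let $H_\theta=\{j:\deg(j)\ge e^{-\theta}\}$.
Call $S$ \emph{$\theta$-good} if the elements $j_1,j_2,\dots$ of $S\setminus H_\theta$, in order of non-increasing degree, satisfy $\deg(j_\ell)\le e^{-\theta}r^{-\ell}$ for all $\ell$.

\paragraph{Few thresholds give a large heavy set.}
We have
\[
 \int_0^\infty|H_\theta|e^{-\theta}\,d\theta=\sum_j\deg(j)\le q .
\]
So the set of $\theta$ with $|H_\theta|>e^\theta$ has measure at most $q$.

\paragraph{Few thresholds are bad for a given set.}
This step is the classical rising sun argument.
Fix $S$ in the support of $\nu$, and let $z_1\ge z_2\ge\cdots$ be the numbers $\ln(1/\deg(j))$ for $j\in S$.
Define $v_0=\infty$ and $v_a=\min(v_{a-1},z_a)-\ln r$.
The union $F$ of the intervals $[v_a,v_a+\ln r]$, for $1\le a\le|S|$, has measure at most $q\ln r$.
By induction, $F$ contains $[v_a,z_a]$ for every $a$.
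Indeed, if $z_a\le v_{a-1}$ then $[v_a,z_a]$ is the $a$-th interval, and otherwise it is covered by the $a$-th interval and $[v_{a-1},z_{a-1}]$.

If $S$ is not $\theta$-good, then for some $\ell\ge1$ the interval $[\theta,\theta+\ell\ln r]$ contains $\ell$ consecutive terms $z_{a-\ell+1},\dots,z_a$.
In that case
\[
 v_a\le z_{a-\ell+1}-\ell\ln r\le\theta\le z_a ,
\]
and so $\theta\in F$.

\paragraph{Choosing the threshold.}
By the two bounds above, the function
\[
 \mathbf 1\bigl[|H_\theta|>e^\theta\bigr]+\Pr_{S\sim\nu}[S\text{ is not $\theta$-good}]
\]
has integral at most $q+q\ln r=\gamma\ln R$ over $[0,\ln R]$.
Choose $\theta$ in this interval at which its value is at most $\gamma$.
Since $\gamma<1$, we have $|H_\theta|\le e^\theta$.
Take $t=\lfloor e^\theta\rfloor$ and $H=H_\theta$, and let $\G$ be the family of $\theta$-good sets.
\end{proof}

\section{Proof of the Second Lower Bound}
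We now prove the general form of Theorem~\ref{thm:intro-lossless}.

\begin{theorem}\label{thm:lossless}
Let $C\colon\{0,1\}^k\to\pmo^n$ be a $(q,\delta,\alpha,\beta)$-RLDC with $\alpha+\beta>1$, and let $\varepsilon>0$.
Then
\[
 k=O\left(\frac{n}{(\delta n)^{1/((\lambda+\varepsilon)q)}}\right),
\]
where the implied constant depends only on $\alpha$, $\beta$, and $\varepsilon$.
\end{theorem}

In this section the parameters $\eta$, $K$, and $r$ take new values.
Let
\[
 \mu=\alpha\left(1-\frac1{\lambda+\varepsilon}\right),\qquad
 \eta=\frac{\mu-\sigma}4>0,\qquad
 r=\frac1e\,(\delta n)^{1/((\lambda+\varepsilon)q)} .
\]
Fix an integer $K$, depending only on $\eta$, that satisfies
\begin{equation}\label{eq:K}
 \eta^2K\ge36\qquad\text{and}\qquad e^2K^3e^{-\eta^2K/2}\le\frac14 .
\end{equation}
If $r<K^2$, the theorem follows from $k\le n$.
We therefore assume $r\ge K^2$, which implies $\delta n>1$, and set $p=1/\lfloor r/K^2\rfloor$.
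Thus $1/p$ is an integer and $K^2\le pr\le2K^2$.

\subsection{Sample-Based Decoders from RLDCs}
\begin{lemma}\label{lem:sample-decoder}
Let $W$ contain each coordinate independently with probability $p$.
For each $i\in[k]$ there is a randomized algorithm which, for every $x$, outputs $x_i$ with probability at least $2/3$ when given $(W,C(x)|_W)$.
\end{lemma}

\subsubsection{Constructing the Decoder}
Fix $i$ and write $c=C(x)$.
Let $T_1,T_2,\dots$ be independent samples from $\tau$, also independent of $W$.

\begin{definition}[Certificate]
Let $t\in\N$.
A \emph{$t$-certificate} is a patch $\pi$ with $|\pi|\le t$, together with a set $U\subseteq\N$, such that:
\begin{enumerate}
 \item $T_u$ accepts $c^\pi$ for every $u\in U$.
 \item The petals $L_\pi(T_u)$, $u\in U$, are pairwise disjoint subsets of $W$.
 \item $u\le Kt\,p^{-|L_\pi(T_u)|}$ for every $u\in U$.
\end{enumerate}
It is \emph{large} if $|U|\ge(\sigma+3\eta)Kt$.
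\end{definition}

The third condition plays the role of the Horvitz--Thompson weights in~\cite{GGS26b}.
A petal of size $\ell$ is sampled with probability $p^\ell$, and it has $Ktp^{-\ell}$ admissible positions in the list.

\begin{construction}
Draw the trees $T_u$ for $u\le Knp^{-q}$.
Output $1$ if a large $t$-certificate exists for some integer $1\le t\le\delta n$, and output $0$ otherwise.
\end{construction}

No later tree can appear in such a certificate.
Also, the decoder can test a candidate $(\pi,U)$ from $(W,c|_W)$ alone.
It simulates each $T_u$, answering from the patch or from the sample, and discards the candidate if an unpatched coordinate outside $W$ is queried.

\subsubsection{Analysis of the Decoder}
Lemma~\ref{lem:sample-decoder} is the conjunction of the next two claims.

\begin{claim}[Soundness]\label{claim:soundness}
If $x_i=0$, the decoder outputs $1$ with probability at most $1/3$.
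\end{claim}

\begin{claim}[Completeness]\label{claim:completeness}
If $x_i=1$, the decoder outputs $1$ with probability at least $2/3$.
\end{claim}

The soundness proof counts tuples of disjoint sets, as in the upper tail bounds of Erd\H{o}s and Tetali~\cite{ET90} and Janson~\cite{Jan90}.
It uses a few trees to describe the patch and the others to test it, in the manner of sample compression~\cite{LW86}.

\begin{proof}[Proof of Claim~\ref{claim:soundness}]
Fix an integer $1\le t\le\delta n$.
Let $N=Kt$ and $m=\lfloor\eta N\rfloor$.
By \eqref{eq:K}, we have $3t\le\eta N$ and $m\ge\eta N/2$.

For $0\le h\le t$, let $Z_h$ be the number of pairs $(\pi,\mathbf u)$ such that:
\begin{itemize}
 \item $|\pi|=h$, and $\mathbf u=(u_1,\dots,u_{3h+m})$ is a sequence of distinct positive integers;
 \item $\pi$ and the entries of $\mathbf u$ form a $t$-certificate;
 \item $\pi$ is rigid for $T_{u_1},\dots,T_{u_{3h}}$.
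\end{itemize}
Let $Z=\sum_{h=0}^tZ_h/(3h)!$.

\paragraph{A large certificate makes $Z$ large.}
Apply Lemma~\ref{lem:pruning} to a large $t$-certificate.
The result $(\pi',U')$ is again a $t$-certificate, and it remains one if $U'$ is replaced by a subset.
Moreover,
\[
 |U'\setminus J|\ge(\sigma+3\eta)N-3t\ge(\sigma+2\eta)N .
\]
Any ordering of $J$, followed by any $m$ distinct elements of $U'\setminus J$, gives a sequence counted by $Z_{|\pi'|}$.
Therefore
\begin{equation}\label{eq:Zlarge}
 Z\ge\bigl(|U'\setminus J|-m\bigr)^m\ge\bigl((\sigma+\eta)N\bigr)^m .
\end{equation}

\paragraph{The expectation of $Z$ is small.}
Fix $h$, and let $T'_1,\dots,T'_{3h+m}$ be independent samples from $\tau$.
Let $\Pi$ be the set of patches $\pi$ of size $h$ that are rigid for the first $3h$ of these trees, and for which each of the last $m$ trees accepts $c^\pi$.
By Lemma~\ref{lem:kraft}, the first $3h$ trees leave at most $2^h$ candidates.
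For each candidate, $c^\pi$ is within distance $h\le\delta n$ of $c$.
The last $m$ trees are independent of the first $3h$, so \eqref{eq:no} gives
\[
 \E|\Pi|\le2^h\sigma^m .
\]

For each fixed sequence $\mathbf u$ of distinct indices, $(T_{u_a})_a$ has the same distribution as $(T'_a)_a$.
Given the trees and a patch under which their petals are disjoint, the petals all lie in $W$ with probability $\prod_ap^{|L_\pi(T'_a)|}$.
Sum over $\mathbf u$, and then drop the requirements that all petals be disjoint and all indices distinct.
This gives
\[
 \E Z_h\le\E\left[\sum_{\pi\in\Pi}\ \prod_{a=1}^{3h+m}\ \sum_{u\in\N}p^{|L_\pi(T'_a)|}\,\mathbf 1\Bigl[u\le Np^{-|L_\pi(T'_a)|}\Bigr]\right]
 =N^{3h+m}\,\E|\Pi| .
\]
Consequently,
\begin{equation}\label{eq:Zsmall}
 \E Z\le(\sigma N)^m\sum_{h=0}^t\frac{(2Kt)^{3h}}{(3h)!}\le(\sigma N)^mK^{3t}e^{2t}.
\end{equation}

\paragraph{Conclusion.}
Since $\sigma+\eta\le1$, we have $\sigma/(\sigma+\eta)\le1-\eta\le e^{-\eta}$.
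By \eqref{eq:Zlarge}, \eqref{eq:Zsmall}, and Markov's inequality, a large $t$-certificate exists with probability at most
\[
 e^{-\eta m}K^{3t}e^{2t}\le\bigl(e^2K^3e^{-\eta^2K/2}\bigr)^t\le4^{-t}.
\]
The sum of these bounds over $t\ge1$ is $1/3$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:completeness}]
Let $\nu$ be the distribution of $Q_T(c)$ for $T\sim\tau$ conditioned on accepting $c$.
Apply Lemma~\ref{lem:extraction} with $R=\delta n$ and our value of $r$, for which $\gamma=1/(\lambda+\varepsilon)<1$.
Let $t$, $H$, and $\G$ be its output, and let $N=Kt$.
We use the patch $\pi=(H,c|_H)$, so $c^\pi=c$.

Call a tree $T$ \emph{good} if it accepts $c$ and $Q_T(c)\in\G$.
By \eqref{eq:yes}, a random tree is good with some probability $\mu'\ge\alpha(1-\gamma)=\mu$.
Call an index $u$ \emph{active} if $T_u$ is good, $L_\pi(T_u)\subseteq W$, and $u\le Np^{-|L_\pi(T_u)|}$.
Let $Y$ be the number of active indices.
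As $1/p$ is an integer, $\E Y=\mu'N$.

\paragraph{Few petals intersect.}
Let $P$ be the number of ordered pairs of distinct active indices whose petals intersect.
Let $T,T'\sim\tau$ be independent, with petals $L,L'$.
Both petals lie in $W$ with probability $p^{|L\cup L'|}$, and they have at most $N^2p^{-|L|-|L'|}$ admissible pairs of positions.
Hence
\begin{equation}\label{eq:pairs}
 \E P\le N^2\,\E\Bigl[\mathbf 1[T,T'\text{ are good and }L\cap L'\ne\emptyset]\;p^{-|L\cap L'|}\Bigr].
\end{equation}
Fix a good $T$, and list $L$ as $j_1,j_2,\dots$ in order of non-increasing degree.
If $\ell$ is the largest index with $j_\ell\in L'$, then $|L\cap L'|\le\ell$.
The probability that $T'$ is good and $j_\ell\in L'$ is at most $\deg(j_\ell)\le1/(tr^\ell)$.
Using $pr\ge K^2$, we obtain
\[
 \E P\le\frac{N^2}t\sum_{\ell\ge1}(pr)^{-\ell}\le\frac{2N^2}{tK^2}=\frac{2N}K .
\]

\paragraph{Many indices are active.}
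The calculation behind \eqref{eq:pairs} also shows that the expected number of ordered pairs of distinct active indices with disjoint petals is at most $(\mu'N)^2=(\E Y)^2$.
Thus $\Var(Y)\le\E Y+\E P\le2N$.
The inequalities of Chebyshev and Markov, together with $N\ge K$ and \eqref{eq:K}, give
\[
 \Pr\bigl[Y<(\mu-\eta/2)N\bigr]+\Pr\bigl[P>\eta N/2\bigr]\le\frac8{\eta^2N}+\frac4{\eta K}\le\frac{12}{\eta^2K}\le\frac13 .
\]
Suppose that neither event occurs.
Let $U$ consist of the active indices whose petal is disjoint from that of every other active index.
Then
\[
 |U|\ge Y-P\ge(\mu-\eta)N=(\sigma+3\eta)N,
\]
so $(\pi,U)$ is a large $t$-certificate.
\end{proof}

\subsection{Completing the Proof}
\begin{proof}[Proof of Theorem~\ref{thm:lossless}]
By Lemma~\ref{lem:sample-decoder} and Fact~\ref{fact:sample},
\[
 (1-h_2(1/3))\,k\le pn\le\frac{2K^2n}{r}=\frac{2eK^2\,n}{(\delta n)^{1/((\lambda+\varepsilon)q)}} ,
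\]
and $K$ depends only on $\alpha$, $\beta$, and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-lossless}]
Apply Theorem~\ref{thm:lossless} with $\lambda=2$.
Since $n\ge k$ and $\delta\le1$,
\[
 \frac nk=\Omega_\varepsilon\left((\delta n)^{\frac1{(2+\varepsilon)q}}\right)=\Omega_\varepsilon\left(\delta\,k^{\frac1{(2+\varepsilon)q}}\right).
\]
If $\delta$ is constant and $n=O(k)$, taking $\varepsilon=1$ gives $k^{1/(3q)}=O(1)$, that is, $q=\Omega(\log k)$.
\end{proof}

\begin{thebibliography}{BGHSV06}
\small

\bibitem[AGKM23]{AGKM23}
O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar.
A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation.
In \emph{STOC}, 2023.

\bibitem[BBC+26]{BBC26}
A.~R. Block, J.~Blocki, K.~Cheng, E.~Grigorescu, X.~Li, Y.~Zheng, and M.~Zhu.
Exponential lower bounds for 2-query relaxed locally decodable codes.
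arXiv:2602.20278, 2026. Extended abstract in \emph{CCC}, 2023.

\bibitem[BGHSV06]{BGHSV06}
E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan.
Robust PCPs of proximity, shorter PCPs, and applications to coding.
\emph{SIAM Journal on Computing}, 36(4), 2006.

\bibitem[BHKL25]{BHKL25}
A.~Basu, J.-T. Hsieh, P.~K. Kothari, and A.~D. Lin.
Improved lower bounds for all odd-query locally decodable codes.
In \emph{FOCS}, 2025.

\bibitem[Car26]{Car26}
G.~Carenini.
Work on sample-based simulation of non-adaptive property testers, 2026.
Cited here as described in \cite[Section~2.3]{GGS26b}.

\bibitem[CLM26]{CLM26}
K.~Cheng, X.~Li, and S.~Mao.
When relaxation does not help: RLDCs with small soundness yield LDCs.
arXiv:2603.03717, 2026.

\bibitem[CY24]{CY24}
G.~Cohen and T.~Yankovitz.
Asymptotically-good RLCCs with $(\log n)^{2+o(1)}$ queries.
In \emph{CCC}, 2024.

\bibitem[DGL23]{DGL23}
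M.~Dall'Agnol, T.~Gur, and O.~Lachish.
A structural theorem for local algorithms with applications to coding, testing, and verification.
\emph{SIAM Journal on Computing}, 2023. arXiv:2010.04985.

\bibitem[ET90]{ET90}
P.~Erd\H{o}s and P.~Tetali.
Representations of integers as the sum of $k$ terms.
\emph{Random Structures \& Algorithms}, 1(3), 1990.

\bibitem[FLV15]{FLV15}
E.~Fischer, O.~Lachish, and Y.~Vasudev.
Trading query complexity for sample-based testing and multi-testing scalability.
In \emph{FOCS}, 2015.

\bibitem[GGS26a]{GGS26a}
G.~Goldberg, T.~Gur, and S.~Saraogi.
Nearly tight lower bounds for relaxed locally decodable codes via robust daisies.
arXiv:2511.21659.

\bibitem[GGS26b]{GGS26b}
G.~Goldberg, T.~Gur, and S.~Saraogi.
Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz--Thompson estimator.
arXiv:2611.04678, 2026.

\bibitem[GKMM25]{GKMM25}
E.~Grigorescu, V.~M. Kumar, P.~Manohar, and G.~Mon.
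Relaxed vs.\ full local decodability with few queries: Equivalence and separations for linear codes.
arXiv:2511.02633, 2025.

\bibitem[GL19]{GL19}
T.~Gur and O.~Lachish.
A lower bound for relaxed locally decodable codes.
arXiv:1904.08112, 2019.

\bibitem[Gol23]{Gol23}
O.~Goldreich.
On the lower bound on the length of relaxed locally decodable codes.
\emph{ECCC}, 2023.

\bibitem[Gol24]{Gol24}
O.~Goldreich.
On the relaxed LDC of BGHSV: A survey that corrects the record.
\emph{ECCC}, 2024.

\bibitem[Jan90]{Jan90}
S.~Janson.
Poisson approximation for large deviations.
\emph{Random Structures \& Algorithms}, 1(2), 1990.

\bibitem[JM25]{JM25}
O.~Janzer and P.~Manohar.
A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs.
In \emph{FOCS}, 2025.

\bibitem[KdW04]{KdW04}
I.~Kerenidis and R.~de~Wolf.
Exponential lower bound for 2-query locally decodable codes via a quantum argument.
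\emph{Journal of Computer and System Sciences}, 69(3), 2004.

\bibitem[KM24]{KM24}
V.~M. Kumar and G.~Mon.
Relaxed local correctability from local testing.
In \emph{STOC}, 2024.

\bibitem[KT00]{KT00}
J.~Katz and L.~Trevisan.
On the efficiency of local decoding procedures for error-correcting codes.
In \emph{STOC}, 2000.

\bibitem[LW86]{LW86}
N.~Littlestone and M.~K. Warmuth.
Relating data compression and learnability.
Manuscript, 1986.

\bibitem[Nay99]{Nay99}
A.~Nayak.
Optimal lower bounds for quantum automata and random access codes.
In \emph{FOCS}, 1999.

\end{thebibliography}
\end{document}
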